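\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill$\Box$\par\medskip}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathfrak e}
\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tri}{X_{\rm tri}}

\begin{document}
\title[Eigenvarieties at Arthur points]{The equations of a unitary eigenvariety at an Arthur point}
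\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Since Ribet, classes in Selmer groups have been built by deforming a reducible Galois representation into irreducible ones. This paper asks how precisely the space of deformations records the number of classes.

Our starting point is the main theorem of Bella\"iche and Chenevier \cite[Thm.~9.1.2]{BC}. Let $E$ be an imaginary quadratic field and $\rho$ an $n$-dimensional automorphic representation of $G_E$, with $\rho\simeq\rho^\bot(1)$ and sign $-1$. A non-tempered automorphic form gives a point $z$, with Galois representation $\chi\oplus\rho\oplus1$, on an $(n+1)$-dimensional eigenvariety $X$ of $\mathrm U(n+2)$. They bound the dimension $t$ of the tangent space at $z$:
\begin{equation}\label{eq:BC}
t\le h\Big(n+\frac{h+1}2\Big).
\end{equation}
Here we take $h=\dim H^1_f(E,\rho)$; they obtain the bound for the dimension of a certain subspace. They assume that all exterior powers of $\rho$ are irreducible, that two auxiliary Selmer groups vanish, and that $0$ and $-1$ are not Hodge--Tate weights of $\rho$, which leaves out elliptic curves. Saito--Kurokawa points have since been studied in the same spirit by Berger and Betina \cite{BB} and by Manji, Th{\o}gersen and Wu \cite{MTW}. A bound like \eqref{eq:BC} says that a singular point forces a large Selmer group. It does not say which singularities occur, or that any do.

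We compute the completed local ring of $X$ at $z$ (Theorem \ref{main}). It is the degree zero part of a graded ring whose principal equations are $Ax=0$, where $x$ is a vector of coordinates on the Selmer group and $A$ is an alternating matrix. The theorem assumes the vanishing of no Selmer group and the irreducibility of $\rho$ only. It covers a range of refinements, and it allows the weights $0$ and $-1$. The ring is always Cohen--Macaulay. Under the hypotheses of \cite{BC} we find that \eqref{eq:BC} is an \emph{equality}, that the Cohen--Macaulay type is $\binom{h+n-1}{n}$, and that the weight map has degree at least $(3^h+1)/4$ at $z$ (Theorem \ref{thmBC}). Elliptic curves give Gorenstein points on a threefold, with $t\ge2+h(h+1)/2$ (Theorem \ref{thmell}). Curves of rank three thus provide singular points of the sort looked for in \cite[\S9.5.3]{BC}.

The proof has three steps. Global reciprocity imposes one linear relation on the equations of the deformation space, and this relation produces $A$. We then add Taylor--Wiles primes. They cannot kill the obstructions, but a computation with commutators shows that they make $A$ generic, so that the enlarged deformation ring is a domain. Finally we patch $p$-adic automorphic forms around $z$.

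Several tools are borrowed. The ideals $(Ax,\Pf A)$ are those of Huneke and Ulrich \cite{HU}. The computation at $p$ adapts an argument of Bergdall \cite{Be} and of Breuil, Hellmann and Schraen \cite{BHS2}. Patching at a point of characteristic zero with no residual hypothesis follows Pan \cite{Pa}, Newton--Thorne \cite{NT} and Thorne \cite{Th}, and our auxiliary level structures are Thorne's. Galois cohomology along an ultrafilter is used as by Sweeting \cite{Sw}.

Section 1 contains the statements and Section 2 the commutative algebra. Sections 3 and 4 concern Galois representations, and Section 5 automorphic forms. The proofs are completed in Section 6, which ends with what remains open.

\section{Statement of the theorems}

\subsection{Notations and hypotheses}\label{hyp}

We use the conventions of \cite{BC}, cited in its arXiv version. The prime $p=v\bar v$ splits in $E$, and $c$ is a complex conjugation. The coefficient field $L$ is a large finite extension of $\Q_p$, with integers $\OO$. The cyclotomic character $\chi$ has Hodge--Tate weight $-1$, and $\rho^\bot$ is the dual of the conjugate of $\rho$ by $c$. We put $m=n+2$ and $r_0=\chi\oplus\rho\oplus1$.

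\begin{itemize}
\item[(H1)] The representation $\rho:G_E\to\GL_n(L)$, $n\geq1$, is absolutely irreducible. It is attached to $\pi|\det|^{1/2}$, where $\pi$ is cuspidal, conjugate self-dual and unramified above $p$, and the parameter of $\pi_\infty$ is a sum of distinct characters $(z/\bar z)^{l}$ with $l\in\frac12+\Z$.
\end{itemize}
So $\rho\simeq\rho^\bot(1)$ is pure of weight $-1$, and crystalline at $v$ with weights $k_1<\dots<k_n$. We choose a non-critical refinement $(\varphi_1,\dots,\varphi_n)$ of $\rho_{|G_v}$ and integers $0\le a\le b\le n$, and we put $e=b-a$.
\begin{itemize}
\item[(H2)] We have $k_j\le-1$ for $j\le a$, $k_j\notin\{-1,0\}$ for $a<j\le b$, and $k_j\ge0$ for $j>b$. The refinement
$$\FF=(\varphi_1,\dots,\varphi_a,\,1,\,\varphi_{a+1},\dots,\varphi_b,\,p^{-1},\,\varphi_{b+1},\dots,\varphi_n)$$
of $r_0$ is regular: for each $j$, the product of its first $j$ terms is a simple eigenvalue of Frobenius on $\Lambda^jD_{\rm crys}(r_0)$.
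\end{itemize}
The refinement of \cite[\S9]{BC} has $e=n$. The case $e=0$ is of the type used by Skinner and Urban \cite{SU}.

Let $G$ be the unitary group of a definite hermitian form in $m$ variables over $E$. Let $S$ be a finite set of primes containing $p$ and those where $E$, $G$ or $\rho$ ramify. Consider the eigenvariety of $G$ of a neat tame level, hyperspecial outside $S$, with one of the weights fixed \cite[\S7.3]{BC}. It is reduced and equidimensional of dimension $n+1$, with weight map $\kappa$. It carries a pseudocharacter $T$, normalized as in \cite[\S8.2.2]{BC}, and characters $\delta_1,\dots,\delta_m$ of $\Q_p^*$. At a classical point with Hodge--Tate weights $\kappa_1\le\dots\le\kappa_m$, the character $\delta_i$ is the $(-\kappa_i)$-th power on $\Z_p^*$, and $(p^{\kappa_i}\delta_i(p))_i$ is the refinement.

We use freely the Galois representations $r_\Pi$ of the automorphic representations $\Pi$ of $G$, and local-global compatibility at split primes \cite{La,Ca}. Call $\Pi$ \emph{minimal} if, at each place over $S-\{p\}$, the monodromy operator of $r_\Pi$ lies in the closure of the conjugacy class of that of $r_0$.
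\begin{itemize}
\item[(H3)] There is a point $z$ with $T_z=\operatorname{tr}r_0$, whose characters $\delta_i$ are given by $r_0$ and $\FF$ through the formulas above. There is a Hecke operator $f$ at the primes of $S-\{p\}$ which kills every non-minimal $\Pi$ of regular weight (of any level outside $S$), and which is not nilpotent on the generalized eigenspace of $z$.
\end{itemize}
The \emph{minimal eigenvariety} $X$ is the union of the components of a small neighbourhood of $z$ in which minimal classical points are Zariski dense. We will see that it is the one of \cite{BC} in their situation. We write $t$ for the dimension of its tangent space at $z$.

Let $(D_j)$ be the triangulation of $D=D_{\rm rig}(\rho_{|G_v})$ defined by $(\varphi_j)$. Note that $\rho(-1)_{|G_{\bar v}}\simeq\rho^*_{|G_v}$. Let $H^1_\FF(E,\rho(-1))$ be the space of classes which are unramified away from $p$ and whose restriction to $v$ and $\bar v$ lies in
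\begin{equation}\label{eq:loc}
H^1(D_b(-1))\oplus H^1((D/D_a)^*).
\end{equation}
We set
$$h=\dim H^1_f(E,\rho),\qquad d=\dim H^1_\FF(E,\rho(-1))-e .$$
We have $d\ge0$ by Lemma \ref{table}.

\subsection{The results}

Let $\PP$ be the ring of formal power series over $L$ in the variables
$$u_1,\dots,u_\nu,\qquad x_1,\dots,x_h,\qquad y_1,\dots,y_{e+d},\qquad g,$$
of degrees $0$, $1$, $-1$ and $-2$ respectively. The part $\PP_i$ of degree $i$ is a finite module over the local ring $\PP_0$. A \emph{system of equations} is an alternating $h\times h$ matrix $A$ with entries in the maximal ideal of $\PP_0$, together with elements $\beta_1,\dots,\beta_d\in\PP_{-1}$ without linear term. Its ring is
\begin{equation}\label{eq:ring}
\big(\PP/(Ax,\ \Pf A,\ \beta)\big)_0,
\end{equation}
where $\Pf A=0$ for odd $h$. We write $d'\le\min(d,h)$ for the rank of the matrix of coefficients of the monomials $gx_i$ in the $\beta_j$.

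\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}. Then $h\ge1$, and $\widehat\OO_{X,z}$ is the ring of a system of equations with $\nu=n-e$. Moreover:
\begin{itemize}
\item[(i)] $\OO_{X,z}$ is Cohen--Macaulay of type $\binom{h+e-1}{e}$. In particular $\kappa$ is flat at $z$.
\item[(ii)] If $h\neq2$, then
$$t=n-e+h(e+d)+\binom{h-d'+1}{2}.$$
If $h=2$, then $t$ is this number or one less.
\item[(iii)] If $d=0$, the multiplicity of $X$ at $z$, and hence the degree of $\kappa$ at $z$, is at least the coefficient of $Z^{h-1}$ in
$$\frac{(1+Z)^h}{(1-Z)^e(1-4Z^2)}.$$
This coefficient is at least $(3^h-(-1)^h)/4$.
\end{itemize}
\end{theorem}

In the next two theorems we grant, as \cite{BC} does, the assumptions Rep($m$) and AC of \cite[\S\S6.8--6.9]{BC}. They are instances of the endoscopic classification for unitary groups (see the appendix of \cite{BC}, and \cite{CZ} for definite groups). They serve only to produce the point $z$ and to check (H3).

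\begin{theorem}\label{thmBC}
Let $\rho$, $X$ and $z$ be as in \cite[\S9.1]{BC}, with assumptions {\rm(4)} and {\rm(6)} there replaced by the absolute irreducibility of $\rho$. Then Theorem \ref{main} applies with $e=n$. If moreover $H^1_f(E,\rho(-1))=0$, then $d=0$, $h$ is odd, and
$$t=h\Big(n+\frac{h+1}2\Big).$$
In that case $X$ is smooth at $z$ if and only if it is Gorenstein at $z$, if and only if $h=1$.
\end{theorem}

\begin{theorem}\label{thmell}
Let $\mathcal A/\Q$ be an elliptic curve with good reduction at $p$, whose bad primes split in $E$. Let $\rho=V_p\mathcal A_{|G_E}$, so that $h$ is the corank of the $p^\infty$-Selmer group of $\mathcal A$ over $E$. Then $r_0$ defines a point $z$ of an eigenvariety of $\mathrm U(4)$ which satisfies {\rm(H1)--(H3)} with $a=b=1$. The threefold $X$ is Gorenstein at $z$, and
$$t\ge2+\frac{h(h+1)}2,$$
with equality if $d=0$.
\end{theorem}

For instance, the curve $y^2+y=x^3-7x+6$ has rank $3$, so it gives points with $t\ge8$.

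\section{Some Pfaffian rings}

\subsection{The Cohen--Macaulay property}

In this section $h\geq1$ and $\nu,e,d\ge0$ are arbitrary.

\begin{prop}\label{algebra}
Let $\bar R$ be the ring \eqref{eq:ring}, and assume $\dim\bar R\le\nu+e+1$. Then $\bar R$ is Cohen--Macaulay of dimension $\nu+e+1$ and of type $\binom{h+e-1}e$. If $d=0$, its multiplicity satisfies the bounds of Theorem \ref{main}{\rm(iii)}.
\end{prop}

\begin{pf}
Let $\mathbf A$ be a generic alternating matrix, of degree $0$, and $\mathcal Q$ the tautological quotient bundle on $\mathbb P^{h-1}$. The ideal $(\mathbf Ax,\Pf\mathbf A)$ of $L[\mathbf A,x]$ is prime \cite[\S5]{HU}. Its variety is the birational image of the total space of $\Lambda^2\mathcal Q^*\oplus\OO(-1)$. This homogeneous bundle is completely reducible, so the variety is normal \cite{Ke}. Put
$$\mathcal V=\Lambda^2\mathcal Q\oplus\OO(1)^{e+d}\oplus\OO(2),\qquad Y=\Spec_{\mathbb P^{h-1}}\operatorname{Sym}\mathcal V .$$
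By normality, for $j\ge0$ the part of degree $j$ of $L[\mathbf A,x,y,g]/(\mathbf Ax,\Pf\mathbf A)$ is $N_j=H^0(Y,\OO(j))$.

The map $Y\to\Spec N_0$ is proper and birational, and $\dim Y=\binom h2+e+d+1$. Since $\det\Lambda^2\mathcal Q=\OO(h-2)$, we have $\omega_Y=\OO(e+d)$. For $j\ge0$, the bundle $(\operatorname{Sym}\mathcal V)(j)$ is a sum of Schur functors of $\mathcal Q$ twisted by non-negative powers of $\OO(1)$. By Bott's theorem it has no higher cohomology. Grothendieck duality now shows that $N_j$ is a maximal Cohen--Macaulay $N_0$-module, with canonical dual $N_{e+d-j}$, for $0\le j\le e+d$.

Adjoin the variables $u$ and complete at the origin. Form the Koszul complex of the $\binom h2+d$ elements $\mathbf A_{ij}-A_{ij}$ and $\beta_j$. Its part of degree $0$ has $H_0=\bar R$, and its terms are sums of copies of $N_0,\dots,N_d$. Its homology is supported on $\Spec\bar R$, whose codimension is at least the length of the complex. By the acyclicity lemma it is a resolution, and $\bar R$ is Cohen--Macaulay of dimension $\nu+e+1$. The canonical dual of this resolution is the part of degree $e$ of the same Koszul complex. So the canonical module of $\bar R$ is $(\PP/(Ax,\Pf A,\beta))_e$. The relations lie in $\m_{\PP_0}\PP_e$, so this module is minimally generated by the monomials of degree $e$ in $x$. This gives the type.

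Let $d=0$. Then $\bar R$ is the quotient of $\widehat N_0[[u]]$ by a regular sequence, so its multiplicity is at least that of $N_0$. The ring $N_0=\bigoplus_lH^0(\operatorname{Sym}^l\mathcal V)$ is generated by its term $l=1$, so its multiplicity is the coefficient of $Z^{h-1}$ in $1/c(\mathcal V^*)$, where $Z$ is the hyperplane class. Now $\Lambda^2\mathcal Q^*=\Omega^2(2)$ is the kernel of a surjection from a trivial bundle onto $\Omega^1(2)$, whose Chern class is $(1+Z)^h/(1+2Z)$. This gives the series of the statement. The coefficient is smallest for $e=0$, when it is $\sum_j\binom h{2j+1}4^j=(3^h-(-1)^h)/4$.
\end{pf}

\subsection{The tangent space}

\begin{lemma}\label{tangent}
The embedding dimension of \eqref{eq:ring} is $\nu+h(e+d)+\binom{h-d'+1}2$ if $h\ne2$, and this number or one less if $h=2$.
\end{lemma}

\begin{pf}
Let $\m$ be the maximal ideal of $\PP_0$. A basis of $\m/\m^2$ is given by the $u_i$, $x_iy_j$ and $gx_ix_j$. The ideal of relations is $\PP_{-1}Ax+\PP_1\beta+(\Pf A)$. The first term lies in $\m^2$, and so does the last unless $h=2$. After a linear change of the $x_i$, the second is spanned modulo $\m^2$ by the $gx_ix_j$ with $i\le d'$.
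\end{pf}

\section{Refined deformations of $\chi\oplus\rho\oplus1$}

\subsection{The adjoint representation}

By the sign theorem \cite{BCs}, the conjugate self-duality of $\rho$ is given by a symmetric matrix $J_\rho$. Let $J$ be the matrix with antidiagonal blocks $1,J_\rho,1$, and put $M^J=J\,{}^t\!MJ^{-1}$. Then $r=r_0$ satisfies
\begin{equation}\label{eq:pol}
r(c\sigma c)=\chi(\sigma)(r(\sigma)^J)^{-1}.
\end{equation}
Let $G_\Q$ act on $\GL_m$, with $G_E$ acting by conjugation through $r_0$ and $c$ by $M\mapsto(M^J)^{-1}$. A \emph{deformation} over a local artinian $L$-algebra $\Lambda$ is a continuous cocycle with values in $1+M_m(\m_\Lambda)$. Its product with $r_0$ is a representation $r$ of $G_E$, and any lift $r$ satisfying \eqref{eq:pol} comes from a deformation.

The torus $\mathbb G_m=\{\operatorname{diag}(Z,1_n,Z^{-1})\}$ is fixed by $G_\Q$. It grades the Lie algebra $\g$ of $\GL_m$, and as $G_\Q$-modules
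$$\g_{\pm2}=L(\pm1),\quad\g_1=\Ind_E^\Q\rho,\quad\g_{-1}=\Ind_E^\Q\rho(-1),\quad\g_0=\ad\rho\oplus\Ind_E^\Q1 .$$

\subsection{The local conditions}

For $\ell\in S-\{p\}$, let $Y_\ell$ be the space of local deformations which are coboundaries on inertia, or equivalently on an open subgroup of inertia. It is smooth, and its tangent space consists of the cocycles with unramified class.

Let $\tri$ be the trianguline variety of a reduction of $r_{0|G_v}$. It is the Zariski closure of the pairs $(r,\delta)$ where $r$ is a framed trianguline representation with regular parameter $\delta$. It is reduced and equidimensional of dimension $m^2+m(m+1)/2$ \cite[\S2]{BHS1}. It contains $(r_0,\delta_z)$, which is a limit of pairs coming from classical points of $X$ (see the proof of Proposition \ref{maps}).

\begin{prop}\label{local}
The completion of $\tri$ at $(r_0,\delta_z)$ is a smooth closed subspace of the space of deformations of $r_{0|G_v}$. So is the hypersurface $Y_p$ on which the weight that is fixed on $X$ is constant. The image $\bigoplus_iL_i\subset\bigoplus_iH^1(\Q_p,\g_i)$ of the tangent space of $Y_p$ is as follows. We have $L_i=H^1_f$ for $i=1,2$, and $L_0$ contains $H^1_f$ with codimension $n-e$. The space $L_{-1}$ is \eqref{eq:loc}, of dimension $n+e$, and $L_{-2}=H^1(\Q_p,L(-1))$.
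\end{prop}

\begin{pf}
The refinement $\FF$ defines a triangulation of $\mathbf D=D_{\rm rig}(r_{0|G_v})$ with weights
$$(s_1,\dots,s_m)=(k_1,\dots,k_a,0,k_{a+1},\dots,k_b,-1,k_{b+1},\dots,k_n).$$
Let $\mathfrak b\subset\End\mathbf D$ be its stabilizer and $\mathfrak q$ the quotient. We write $\mathbf t$ for Fontaine's period.

For each $j$, the space $H^0(\Lambda^jD_{\rm rig}(r)(\delta_1\cdots\delta_j)^{-1})$ is non-zero on a dense subset of $\tri$. It has dimension at most $1$ at our point, by regularity. Cohomology is computed by a complex of vector bundles in degrees $0,1,2$, compatibly with base change \cite{KPX}, and $\tri$ is reduced. Hence these spaces form a line bundle near our point, compatibly with base change. By density, generators of these bundles satisfy the Pl\"ucker and incidence relations. So for any tangent vector $(\tilde{\mathbf D},\tilde\delta)$, the flag of $\mathbf D[1/\mathbf t]$ lifts to a stable flag of $\tilde{\mathbf D}[1/\mathbf t]$ with parameter $\tilde\delta$. The lift is unique, as the terms of $\FF$ are distinct. Thus $\tilde\delta$ is determined by the class of $\tilde{\mathbf D}$, and this class lies in
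$$H=\ker\big(H^1(\End\mathbf D)\to H^1(\mathfrak q[1/\mathbf t])\big).$$

The $\varphi_j$ have complex absolute value $p^{-1/2}$, and $1$ precedes $p^{-1}$ in $\FF$. So no graded piece of $\mathfrak b$ has Frobenius eigenvalue $p^{-1}$, and none has an $H^2$. Hence $H^1(\mathfrak b)\subset H$ has dimension $m(m+1)/2+h^0(\End\mathbf D)$, and the derivative $(\dot\kappa_i):H\to L^m$ of the weights of $\tilde\delta$ is onto. The quotient $H/H^1(\mathfrak b)$ embeds in $H^0(\mathfrak q[1/\mathbf t]/\mathfrak q)$. Its dimension is therefore at most the number of pairs $i<j$ with $s_i>s_j$. By (H2) there are $e$ such pairs in degree $1$, one in degree $2$, and no others.

On $\tri$ the Sen polynomial is given by the weights of $\delta$. On $H$ its derivative is $\mathbb G_m$-invariant, so depends only on the component of degree $0$. That component lies in $H^1(\mathfrak b)$, where the Sen polynomial is read on the triangulation \cite[\S2.3.3]{BC}. So a tangent vector satisfies
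$$\prod_i(Z-\kappa_i-\varepsilon\dot\kappa_i)=\prod_i(Z-s_i-\varepsilon\dot\kappa_i).$$
The factors with $i\le a$ or $i>b+2$ cancel. The other $\kappa_i$ are distinct, and the $s_i$ are obtained from them by a cycle of length $e+2$. Hence $\dot\kappa_{a+1}=\dots=\dot\kappa_{b+2}$, and these are $e+1$ independent conditions on $H$.

The tangent space of $\tri$ thus has dimension at most $m^2+m(m+1)/2$. So $\tri$ is smooth and all our inequalities are equalities. Twisting by characters shows that $Y_p$ is a smooth hypersurface. Crystalline deformations lie in $H$ and have $\dot\kappa=0$, so $L_i\supset H^1_f$. The description of the $L_i$ follows by counting dimensions in each degree.
\end{pf}

\subsection{Auxiliary primes and Selmer groups}\label{aux}

An \emph{auxiliary pair} is a pair $(\gamma,\alpha)$, where $\gamma\in G_E$ has $\chi(\gamma)=1$, the matrix $\rho(\gamma)$ is semisimple, and $\alpha\ne1$ is one of its eigenvalues. For a deformation $r$, we write $\pr_{\gamma,\alpha}$ for the projector onto the generalized eigenspace of $r(\gamma)$ which lifts that of $\alpha$.

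Let $Q$ be a finite, possibly empty, family of such pairs. For each pair and each $N\ge1$, choose a prime $q_N\equiv1\bmod p^N$ which splits in $E$, and a Frobenius element $\phi_N$ above it, with $\phi_N\to\gamma$ in $G_{E,S}$. We take these primes distinct and outside $S$; they form a set $Q_N$. Put $\Gamma=\prod_NG_{E,S\cup Q_N}$ and fix a non-principal ultrafilter $\mathcal U$. A \emph{limit function} on $\Gamma$ is a function $(\sigma_N)\mapsto\lim_{\mathcal U}f_N(\sigma_N)$, where the $f_N$ are continuous and uniformly bounded. We use the same notion for the groups over $\Q$ and for decomposition groups.

For a representation with lattice $V^0$, the cochains made of limit functions compute $(\varprojlim_s\prod_{\mathcal U}H^i(\,\cdot\,,V^0/p^s))[1/p]$. For fixed $s$ these groups are finite of bounded order. So Poitou--Tate duality and the Euler characteristic formula pass to the limit. By the same finiteness, a limit cocycle which is trivial on inertia at $Q$ is an ordinary cocycle of $G_{\Q,S}$.

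For $q=(\gamma,\alpha)\in Q$, let $Y_q$ be the smooth space of tame local limit deformations for which $r((\phi_N))$ is any lift of $r_0(\gamma)$, and a fixed sequence of generators of tame inertia acts by $1+w_q\pr_{\gamma,\alpha}$ with $w_q\in\m_\Lambda$. A \emph{$Q$-deformation} is a limit deformation which lies in $Y_\ell$ for all $\ell\in S\cup Q$. The tangent spaces of the $Y_\ell$ define a Selmer complex for each $\g_i$. We write $H^j_i$ for its cohomology, so that $H^2_i$ is dual to the dual Selmer group.

\begin{lemma}\label{table}
The dimensions of these spaces are
$$\begin{array}{c|ccccc}
i&2&1&0&-1&-2\\\hline
H^1_i&0&h&n-e+|Q|&e+d&1\\
H^2_i&0&h&0&d&0\\
H^3_i&1&0&0&0&0
\end{array}$$
\end{lemma}

\begin{pf}
The space $H^3_i$ is dual to $H^0(\Q,\g_i^*(1))$. For $i\neq0$ the conditions at $Q$ are the unramified ones. For $i=2$ we have $H^1_f(\Q,L(1))=H^1_f(\Q,L)=0$. For $i=1$ the conditions are self-dual. For $i<0$ the Euler characteristic formula gives $\dim H^1_i-\dim H^2_i=\dim L_i-\dim\g_i^{c=1}$, which is $e$ for $i=-1$ and $1$ for $i=-2$. Also $H^2_{-2}=0$, because $H^1(G_{\Q,S},L(2))=0$ by Soul\'e's theorem (see \cite[\S5.2.3]{BC}).

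Let $i=0$. The representation $\rho$ stays absolutely irreducible over $E(\mu_{p^\infty})$. Otherwise it would be isomorphic to its twist by a finite order character ramified at $v$, whereas it is crystalline. Under this condition Thorne proved that $H^1_f(\Q,\ad\rho)=0$ \cite{Th}. So $H^1_f(\Q,\g_0)=0$, and the dual Selmer group vanishes too by the Euler characteristic formula. Our conditions are larger than the Bloch--Kato ones, by $n-e+|Q|$ dimensions in all.
\end{pf}

\subsection{The equations}

We now take $\nu=n-e+|Q|$ in the definition of $\PP$, and view the variables of degree $i$ as coordinates on $H^1_i$.

\begin{prop}\label{equations}
There are a system of equations $(A,\beta)$ and a $Q$-deformation $r$ over $\RR_Q=\PP/(Ax,\beta)$, whose entries in the blocks $\g_i$ have degree $i$, such that every $Q$-deformation is conjugate to a specialization of $r$. The tangent space of $\RR_Q$ is $\bigoplus_iH^1_i$.
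\end{prop}

\begin{pf}
We use Kuranishi's method (see \cite{GM}). Deformations are the solutions of $\partial\mathbf a+\frac12[\mathbf a,\mathbf a]=0$ in a differential graded Lie algebra $C^\bullet$ which computes the cohomology of $\g$. To construct it, take the algebra of homogeneous limit cochains with values in $M_m\times M_m^{\rm opp}$, on which $c$ acts by $(M,M')\mapsto(M'^J,M^J)$. Then $C^\bullet$ is the $(-1)$-eigenspace of the anti-involution which exchanges the two factors and reverses the arguments of a $j$-cochain, with the sign $(-1)^{j(j+1)/2}$. Define $C^\bullet_\ell$ likewise for $\ell\in S\cup Q$.

Each $Y_\ell$ is smooth and stable under conjugation. So it is parametrized by a $\mathbb G_m$-equivariant power series $\mathbf a_\ell$ from its tangent space $T_\ell$ to $C^1_\ell$. The Selmer complex is
$$K^0=C^0,\qquad K^1=C^1\oplus\bigoplus_\ell T_\ell,\qquad K^j=C^j\oplus\bigoplus_\ell C^{j-1}_\ell\quad(j\ge2).$$
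The $Q$-deformations are the zeros of the series $\Phi:K^1\to K^2$ given by
$$\Phi=\big(\partial\mathbf a+\tfrac12[\mathbf a,\mathbf a],\ (\mathbf a_{|\ell}-\mathbf a_\ell)_\ell\big).$$
It satisfies identically $\Psi\Phi=0$, where $\Psi$ is the series of linear maps $K^2\to K^3$ given by
$$\Psi(F,(F_\ell))=\big(\partial F+[\mathbf a,F],\ (F_{|\ell}-\partial F_\ell-\tfrac12[\mathbf a_{|\ell}+\mathbf a_\ell,F_\ell])_\ell\big).$$
The linear term of $\Phi$ and the constant term of $\Psi$ are the differentials of $K^\bullet$.

Split $K^j=B^j\oplus H^j\oplus N^j$ equivariantly, into coboundaries, cohomology, and a complement of the cocycles. By induction on the length, every $Q$-deformation is conjugate to one in $H^1\oplus N^1$. On this subspace, the vanishing of the $B^2$-component of $\Phi$ expresses the $N^1$-component as a power series on $H^1$. Substituting, we get $\Phi=s+s'$, with $s$ valued in $H^2$ and $s'$ in $N^2$. The $B^3$-component of $\Psi\Phi=0$ gives $s'=\Theta s$, where $\Theta$ is a series of linear maps without constant term. So the remaining equations are the components of $s$. By Lemma \ref{table} they are $s_1,\dots,s_h\in\PP_1$ and $\beta_1,\dots,\beta_d\in\PP_{-1}$, and they have no linear term.

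The $H^3$-component of $\Psi\Phi=0$ is a relation
$$\sum x_i's_i+\sum b_j\beta_j=0,\qquad x'_i\in\PP_1,\quad b_j\in\PP_3 .$$
The linear terms of the $x'_i$ are given by the linear term of $\Psi$. In degrees $\ge2$, $K^\bullet$ is the complex of cochains with compact support, and at $\xi\in H^1_1$ this linear term is the bracket with $\xi$ from $H^2_c(\g)$ to $H^3_c(\g)$. Its transpose sends a generator $\mathbf n$ of $H^0(\Q,\g(1))=\g_{-2}(1)$ to $\pm[\xi,\mathbf n]\in H^1(\g_{-1}(1))$. This class is non-zero if $\xi\ne0$, because $\ad\mathbf n:\g_1\to\g_{-1}(1)$ is an isomorphism. So the $x'_i$ have independent linear terms, and we take them as the variables $x_i$.

Each $b_j$ lies in the ideal $(x)$. After adding multiples of the $\beta_j$ to the $s_i$, we therefore get $\sum x_is_i=0$. As $x$ is a regular sequence, $(s_i)=Ax$ with $A$ alternating. We may take $A$ of degree $0$, and it has no constant term.
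\end{pf}

We put
$$R_Q=(\RR_Q)_0,\qquad\bar R_Q=R_Q/(\Pf A),\qquad I=(\RR_Q)_1(\RR_Q)_{-1},$$
and we omit $Q$ when it is empty. We have $R_Q/I=L[[u]]$. Also $I\Pf A=0$, since $\Pf A\cdot x$ is a linear combination of the entries of $Ax$. The characters $\delta_i$ and the elements $w_q$ are invariant under conjugation, so they are defined over $R_Q$. The $w_q$ may be taken among the $u_i$, and $\RR_Q/(w)=\RR$ for compatible choices of $H^1\oplus N^1$.

\begin{lemma}\label{traces}
The representation $r$ is absolutely irreducible outside $V(I)$, and its traces generate $R_Q$ topologically.
\end{lemma}

\begin{pf}
Consider the generalized matrix algebra $\EE_Q=\bigoplus_i\g_i\otimes(\RR_Q)_i$. Its radical, taken modulo its square and $\m_{R_Q}\EE_Q$, has the blocks $\g_1\otimes\langle x\rangle$, $\g_{-1}\otimes\langle y\rangle$ and $\g_{-2}\otimes g$. The extension classes carried by each block are independent. So $R_Q[\Gamma]\to\EE_Q$ is onto, which gives the first assertion. It also shows that $I$ is the total reducibility ideal \cite[Prop.~1.5.1]{BC}. A tangent vector of $R_Q$ with constant traces therefore kills $I$. It is then a block diagonal deformation with constant trace, and so is zero.
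\end{pf}

\section{The choice of the auxiliary primes}

We assume $h\geq1$ in this section.

\subsection{A computation with commutators}

Let $U\subset G_E$ be the kernel of $r_0$. If $V$ is a semisimple representation of $r_0(G_E)$ which is pure of non-zero weight, then $H^1(r_0(G_E),V)=0$. Indeed the Lie algebra of this group is reductive and has no invariants in $V$. So classes in $H^1(E,V)$ may be viewed as homomorphisms on $U$.

\begin{lemma}\label{linear}
Let $V=\rho(j)$ and $V'=\rho^*(j+1)$, written as columns and as rows. Let $\xi_1,\dots,\xi_l\in H^1(E,V)$ and $\eta_1,\dots,\eta_l\in H^1(E,V')$ be two independent families. If rows $\lambda_i$ and columns $\mu_i$ satisfy $\sum\xi_i(\sigma)\lambda_i=\sum\mu_i\eta_i(\sigma)$ for all $\sigma\in U$, then they are all zero.
\end{lemma}

\begin{pf}
The values of $(\xi_i,\eta_i)$ span a subrepresentation of $V^l\oplus V'^l$ which maps onto both factors. If $V\not\simeq V'$ it is the whole space, and we are done. Let $\iota:V\to V'$ be an isomorphism. Then $n\ge2$, as $2k_1\neq-1$. The subrepresentation is spanned by the $(a_i\mathbf v,b_i\iota\mathbf v)$, where $\mathbf v\in V$ and $(a_i,b_i)$ runs through a subspace of $L^l\oplus L^l$ mapping onto both factors. We get $\mathbf v\sum a_i\lambda_i=(\sum b_i\mu_i)\,\iota\mathbf v$. Taking $\mathbf v$ outside the span of $\sum b_i\mu_i$ shows that both sums vanish.
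\end{pf}

Let $\Lambda$ be the quotient of $\RR$ by the $u_i$ and by all quadratic monomials other than the $gx_i$. It lives in degrees $1,0,-1,-2$, and $\Lambda_{\pm1}=\RR_{\pm1}/\m_R\RR_{\pm1}$. The representation $r_\Lambda$ takes its values in the algebra $\e=\bigoplus\e_i$, where $\e_i=\g_i\otimes\Lambda_i$. The ideal $\e_{-1}$ is killed by the radical. The group $G_\Q$ acts on $\e$ by the adjoint action twisted by $r_\Lambda$. The tangent spaces of the $Y_\ell$ at $r_\Lambda$, for $\ell\in S$, define a dual Selmer group $\mathcal H\subset H^1(G_{\Q,S},\e^*(1))$. Let $\mathcal H_Q$ be its subspace defined by
\begin{equation}\label{eq:TW}
\psi(\gamma)(\pr_{\gamma,\alpha})=0
\end{equation}
for all $(\gamma,\alpha)\in Q$.

\begin{lemma}\label{jacobian}
Let $\theta$ run through the derivations of degree $0$ of the ring $\PP$ presenting $\RR_Q$. The cokernel of $\theta\mapsto(\theta(Ax),\theta\beta)\in\Lambda_1^h\oplus\Lambda_{-1}^d$ is dual to $\mathcal H_Q$.
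\end{lemma}

\begin{pf}
At the point $r_\Lambda$, the derivative of $\Phi$ and the map $\Psi$ are the differentials of the Selmer complex of $\ad r_\Lambda$. Cancel the isomorphisms $N^j\otimes\Lambda\to B^{j+1}\otimes\Lambda$. This leaves a complex $H^\bullet\otimes\Lambda$ whose differential on $H^1\otimes\Lambda$ is the Jacobian matrix of the equations. Take $\mathbb G_m$-invariants. As $\Lambda_2=0$, our cokernel is the $H^2$ of the Selmer complex of $\e$. We conclude by Poitou--Tate duality, since the annihilator of the tangent space of $Y_q$ consists of the unramified classes which satisfy \eqref{eq:TW}.
\end{pf}

\begin{lemma}\label{commutator}
There is a $Q$ with $\dim\mathcal H_Q\le h(h+1)/2$.
\end{lemma}

\begin{pf}
It suffices to bound the space of $\psi\in\mathcal H$ which satisfy \eqref{eq:TW} for all auxiliary pairs. Let $\mathfrak s\subset\e$ be the span of all the $\pr_{\gamma,\alpha}$. It is stable under $G_E$. If $r_\Lambda(\sigma)=1$, then $(\sigma\gamma,\alpha)$ is an auxiliary pair with the same projector as $(\gamma,\alpha)$. Hence
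\begin{equation}\label{eq:kill}
\psi(\sigma)(\mathfrak s)=0\quad\text{whenever}\quad r_\Lambda(\sigma)=1 .
\end{equation}

\emph{First step: $\mathfrak s$ contains $\e_{-1}$ and the block $M_n(L)$ of $\e_0$.} After conjugating, we may assume that the image of some Frobenius element is block diagonal. It has weight $-i$ on $\e_i$, so every $G_E$-stable subspace of $\e$ is graded. The $\rho(\gamma)-1$ with $\chi(\gamma)=1$ span a non-zero two-sided ideal of $M_n(L)$, by irreducibility over $E(\mu_{p^\infty})$. Those with $\rho(\gamma)$ semisimple are Zariski dense among them, and are combinations of the projectors with $\alpha\neq1$. So $M_n(L)\subset\mathfrak s$.

Let $\mathfrak n$ be the span of $\log r_\Lambda(U)$. It is graded, and $[\mathfrak n,\mathfrak s]\subset\mathfrak s$. By Lemma \ref{linear}, no non-zero linear form on $\e_1$ kills $[\mathfrak n_1,M_n(L)]$, so $\e_1\subset\mathfrak s$. As $\mathfrak n_{-2}=\e_{-2}$, we get $\g_{-1}\otimes g\Lambda_1=[\e_{-2},\e_1]\subset\mathfrak s$. By Lemma \ref{linear} again, $[\mathfrak n_{-1},M_n(L)]$ maps onto the quotient of $\e_{-1}$ by this subspace.

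\emph{Second step: $\psi$ comes from $\e'=\e/\e_{<0}$.} The module $\e_{-1}^*(1)$ is pure of weight $-3$. By \eqref{eq:kill}, the homomorphism $U\to\e_{-1}^*(1)$ induced by $\psi$ factors through $r_\Lambda(U)$, whose weights are among $-1,1,2$. So it is zero. In terms of Lemma \ref{jacobian}, $\psi$ kills $\Lambda_{-1}^d$. It thus comes from the dual Selmer group of $\e'$, and it is determined by its image in $H^1_f(\Q,\e_1^*(1))$. From now on we work in $\e'$, for which \eqref{eq:kill} also holds.

\emph{Third step.} On $U$, the components of $r_\Lambda-1$ in $\e_1$ are bases $(\xi_i)$ of $H^1_f(E,\rho)$ and $(\eta_i)$ of $H^1_f(E,\rho^*(1))$. Since $\g_1^*(1)\simeq\g_1$, the restriction of $\psi$ to $\e_1$ is given by an $h\times h$ matrix $\omega$. On columns $\mu_i$ and rows $\lambda_i$ it reads
$$\psi(\sigma)(\mu,\lambda)=\sum_{i,j}\omega_{ij}\big(\eta_j(\sigma)\mu_i+\epsilon\lambda_i\xi_j(\sigma)\big),$$
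with a constant $\epsilon\neq0$ independent of $\psi$. The commutator of $\sigma,\sigma'\in U$ is trivial in $\e'$, and the value of $\psi$ on it is $(\sigma-1)\psi(\sigma')-(\sigma'-1)\psi(\sigma)$. Writing that this kills $M_n(L)$, we find
$$\sum_{i,j}(\omega_{ij}+\epsilon\omega_{ji})\big(\xi_i(\sigma)\eta_j(\sigma')-\xi_i(\sigma')\eta_j(\sigma)\big)=0 .$$
Lemma \ref{linear}, applied for each $\sigma'$, gives $\omega+\epsilon\,{}^t\omega=0$. These matrices form a space of dimension at most $h(h+1)/2$.
\end{pf}

\subsection{The enlarged ring is a domain}

We fix $Q$ as in Lemma \ref{commutator}.

\begin{prop}\label{domain}
The ring $\bar R_Q$ is a normal domain of dimension $n+1+|Q|$, regular outside $V(I)$. The $A_{ij}$ with $i<j$ are part of a system of coordinates of $R_Q/I=L[[u]]$.
\end{prop}

\begin{pf}
Let $F\subset(\RR_Q)_1^h\oplus(\RR_Q)_{-1}^d$ be the module of pairs $(A'x,\beta')$ with $A'$ alternating. It contains all the $(\theta(Ax),\theta\beta)$: if $\theta x=Px$, then $A\,\theta x=(AP+{}^tPA)x$ in $\RR_Q$. The space $F/\m F$ embeds in $\Lambda_1^h\oplus\Lambda_{-1}^d$ with codimension $h(h+1)/2$. By Lemmas \ref{jacobian} and \ref{commutator} and Nakayama's lemma, the derivations map \emph{onto} $F$. Write $\beta=By+gCx$, with matrices over $\PP_0$. Reducing modulo $\m$ and the $gx_i$, we see that the $A_{ij}$ with $i<j$ and the entries of $B$ have independent linear terms in $u$.

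Consider a prime of $R_Q$ not containing $I$, say one where $x_1$ is invertible. There $\PP_0$ is regular and $\Pf A$ vanishes. The ideal of $R_Q$ is generated by the $h-1+d$ elements $(Ax)_i/x_1$, $i>1$, and $x_1\beta_j$. Derivations take arbitrary values on these elements modulo the ideal. So $\bar R_Q$ is regular outside $V(I)$, and its components which meet that open set have dimension $\nu+e+1=n+1+|Q|$. The closed set $V(I)$ has dimension $\nu$ if $h$ is odd and $\nu-1$ if $h$ is even. By Proposition \ref{algebra}, $\bar R_Q$ is Cohen--Macaulay.

It remains to check regularity in codimension one. The only case left is the prime $I$ when $e=0$ and $h$ is odd. There $A$ has corank one and $B$ is invertible. So $(\RR_Q)_1$ is locally generated by one element $x_0$, and $(\RR_Q)_{-1}$ by $gx_0$. Thus $I$ is locally generated by $gx_0^2$. By Serre's criterion the local ring $\bar R_Q$ is normal, hence a domain.
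\end{pf}

\section{Patching around an Arthur point}

\subsection{The patched modules}

Let $W$ be the power series ring over $\OO$ of functions bounded by $1$ on a small open polydisc of weights with centre $\kappa(z)$. After shrinking the polydisc, the $p$-adic automorphic forms over $W[1/p]$ have a finite projective direct summand $M\neq0$ whose fibre at $\kappa(z)$ is the part of the generalized eigenspace of $z$ on which $f$ is invertible. Its Hecke algebra is reduced \cite[Prop.~3.9]{Ch}, and by (H3) it defines a union of components of $X$.

Let $Q$ be any family as in \S\ref{aux}. For $(\gamma,\alpha)\in Q$, let $\mu$ be the multiplicity of $\alpha$. The determinant of the first block maps the parahoric subgroup of type $(\mu,m-\mu)$ of $\GL_m(\Q_{q_N})$ onto $\Z/p^N$, and we take the kernel as level at $q_N$. Let $\mathcal S_N$ be the unit ball of the analytic forms over $W$ of this level \cite[\S7.3]{BC}, localized at the residual eigensystem of $z$ outside $S\cup Q_N$. As the level is neat, $\mathcal S_N$ is topologically free over $W[(\Z/p^N)^Q]$. We view this ring as a quotient of $W[[w]]$ by means of the chosen generators of inertia.

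The following commuting operators act on the $\mathcal S_N[1/p]$, each with denominators bounded independently of $N$:
\begin{itemize}
\item[--] $f$ and the Atkin--Lehner operators at $p$;
\item[--] the values of the Galois pseudocharacter, and the pseudodeformation ring $R^{\rm ps}$ of the reduction of $r_{0|G_v}$, both through the completed Hecke algebra;
\item[--] for each $q\in Q$, the coefficients of the Hecke polynomials $P_1,P_2$ of the two blocks \cite[\S3]{Th}, normalized so that $P_1P_2$ is the characteristic polynomial of $\phi_N$.
\end{itemize}
They therefore act on
$$V_j=\Big(\varprojlim_s\ \prod\nolimits_{\mathcal U}\ \mathcal S_N/(\m_W^s+(w)^j)\Big)[1/p],$$
and so does a pseudocharacter $T$ of $\Gamma$.

\begin{lemma}\label{patch}
There is a projective system of Hecke submodules $M_j\subset V_j$, finite projective over $W[1/p][w]/(w)^j$, with $M_j/(w)=M$. Their formation commutes with passage to quotients of $W$ which are finite and flat over $\OO$. The classical forms of a dominant weight $\lambda$ give in the same way submodules $M_j^{\rm cl}(\lambda)\subset M_j\otimes k(\lambda)$, free over $L[w]/(w)^j$ of rank independent of $j$. This inclusion is an equality if $\lambda$ is far enough from the walls.
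\end{lemma}

\begin{pf}
The space $V_1$ is the limit of the forms of parahoric level. Since $q_N\to1$, the limit of the forms of Iwahori level is a module over $L[\Z^m\rtimes\mathfrak S_m]$, for each $q\in Q$. The parahoric and spherical levels are its invariants under $\mathfrak S'=\mathfrak S_\mu\times\mathfrak S_{m-\mu}$ and under $\mathfrak S_m$. Where the resultant of $P_1$ and $P_2$ is invertible, all stabilizers lie in $\mathfrak S'$. So after inverting it, $V_1$ is obtained from the limit of the forms of the original level by the \'etale base change $L[\Z^m]^{\mathfrak S_m}\to L[\Z^m]^{\mathfrak S'}$ (compare \cite[\S\S2--3]{Th}).

That last limit is the sum of the usual finite module of bounded slope and of a module on which a polynomial in the compact operator $u_p$, killing $M$, is invertible. Shrink $W$ and select the branch on which $P_1=(Z-\alpha)^\mu$ at $z$. This identifies $M$ with a direct summand of the localization of $V_1$. Let $\mathfrak j$ be the annihilator of $M$ in a large enough finitely generated algebra of our operators. Then the local cohomology of $V_1$ with support in $\mathfrak j$ is $M$, placed in degree $0$.

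The $(w)$-adic filtration of $V_j$ has graded pieces $V_1\otimes(w)^i/(w)^{i+1}$. So the $\mathfrak j$-power torsion $M_j$ of $V_j$ has graded pieces $M\otimes(w)^i/(w)^{i+1}$, and is projective. The same argument applies over quotients of $W$ and to classical forms. Finally, on the quotient of the forms of weight $\lambda$ by the classical ones, the norm of $u_p$ has a bound which is independent of the level and tends to $0$ as $\lambda$ leaves the walls. This is the local estimate behind the control theorem of \cite[\S7.3]{BC}. For such $\lambda$ the limit of these quotients has no $\mathfrak j$-torsion.
\end{pf}

Let $\T_j\subset\End M_j$ be generated over $W[1/p][w]$ by $T(\Gamma)$, $R^{\rm ps}$, the $\delta_i(p)$ and the coefficients of $P_1,P_2$. It is a nilpotent thickening of $\T_1$.

\subsection{The local equations}

Fix a classical weight $\lambda$. We consider three sets of polynomial equations on the matrices $r(\sigma)$, with coefficients among our operators. Each is stable under conjugation.
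\begin{itemize}
\item[(a)] At places over $S-\{p\}$, a fixed open subgroup of inertia acts unipotently, through a monodromy operator in the closure of the class of that of $r_0$.
\item[(b)] For $\sigma$ in the inertia group at $q\in Q$, with diamond operator $\langle\sigma\rangle$, and for $\phi=(\phi_N)$,
$$(r(\sigma)-\langle\sigma\rangle)P_2(r(\phi))=(r(\sigma)-1)P_1(r(\phi))=0.$$
\item[(c)] $r_{|G_v}$ is semistable of weight $\lambda$, and its Frobenius has characteristic polynomial $\prod(Z-p^{\kappa_i}\delta_i(p))$.
\end{itemize}
That (c) is polynomial over $R^{\rm ps}[1/p]$ is Wang-Erickson's algebraization \cite{WE} of Kisin's construction \cite{Ki}. Namely, the representations of $G_v$ with given residual pseudorepresentation form a stack of finite type over $R^{\rm ps}$, and in its generic fibre the semistable ones of weight $\lambda$ form a closed substack on which $D_{\rm st}$ is a vector bundle with Frobenius.

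\begin{lemma}\label{identities}
Every conjugation-invariant consequence of these equations, written as a polynomial in traces, kills $M_j^{\rm cl}(\lambda)$. A residually absolutely irreducible representation of $\Gamma$ over a local $L$-algebra which satisfies these consequences satisfies the equations themselves.
\end{lemma}

\begin{pf}
Invariants of matrices are polynomials in traces \cite{Pr}. Let $\Pi$ contribute to the classical forms in $\mathcal S_N$. Equation (c) holds for $r_\Pi$, and (a) holds unless $f$ kills $\Pi$. (We use (a) only for regular $\lambda$. The open subgroup can be fixed because the residual representation is.) If no root of $P_1$ is $q_N^i$ times a root of $P_2$ with $|i|\le1$, then $\Pi_{q_N}$ is irreducibly induced from two unramified representations, the first one twisted by the diamond character. So (b) holds after multiplication by a bounded power of the product of these three resultants. The invariant identities pass to the limit, and there $f$ and the resultants are invertible.

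For the second assertion, add to the variables finitely many elements of $\Gamma$ whose images generate the matrix algebra. The open set of generating tuples is a $\mathrm{PGL}_m$-torsor over its quotient. So on this set a stable ideal is generated by its invariants.
\end{pf}

\subsection{From deformation rings to Hecke algebras}

\begin{prop}\label{maps}
There are a surjection $R\to\widehat\OO_{X,z}$ and homomorphisms $R_Q\to\widehat\T_{j,z}$, compatible with traces, with $\delta$ and with $w$. In particular $h\ge1$.
\end{prop}

\begin{pf}
Let $\T$ be the algebra of $X$, or $\T_j$, over a closed polydisc $\Omega$ around $\kappa(z)$, which we shrink freely. It is finite and torsion free over $\OO(\Omega)$, and $z$ is its only point above $\kappa(z)$. Put $\KK=\T\otimes\operatorname{Frac}\OO(\Omega)$. We treat $X$ first. The map will then be onto, as $\widehat\OO_{X,z}$ is generated by traces and $\delta$. Since $\dim R/I=n-e<n+1$, it follows that $h\geq1$ and, by Lemma \ref{traces}, that $T$ is generically absolutely irreducible on $X$. We may use this when we treat $\T_j$.

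Call a classical weight \emph{good} if it is far from the walls and outside a suitable proper closed subset. Good weights accumulate at $\kappa(z)$. At such a weight the refinements are non-critical, no ratio of two of their terms is $1$ or $p$, and $\T_j\otimes k(\lambda)$ acts faithfully on $M_j^{\rm cl}(\lambda)$.

\emph{First step: a graded representation.} The algebra $\EE=\T[\Gamma]/\ker T$ is torsion free, and $\EE\otimes\KK$ is semisimple for $X$ and Azumaya for $\T_j$. So $\EE$ embeds in some $\T^l$ by maps $\sigma\mapsto T(\sigma\sigma_i)$. By \cite[Thm.~1.4.4 and \S1.8.2]{BC} it is a generalized matrix algebra of type $(1,n,1)$, whose idempotents are permuted by the involution $\sigma\mapsto\chi(\sigma)c\sigma^{-1}c$. On the middle block we may assume that the involution is given by $J_\rho$. It is then orthogonal on the factor of $\EE\otimes\KK$ which contains that block. If there is a factor $M_2$ lifting $\chi\oplus1$, the involution is orthogonal there too, by the sign theorem \cite{BCs} at a good point.

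After rescaling a basis vector, we obtain an embedding $\EE\subset M_m(\KK)$ which respects blocks and traces and satisfies \eqref{eq:pol}. Let $\EE_i\subset\KK$ be the module of entries in the blocks $\g_i$, and put
$$P=\T[\EE_iZ^i:\,|i|\le2]\subset\KK[Z^{\pm1}].$$
We have $\EE_{\pm1}^2\subset\EE_{\pm2}$, and $\EE_i\EE_{-i}\subset\m_z$ for $i\neq0$. So $P_0=\T$, each $P_i$ is finite and torsion free, and $\m_z$ and the $P_i$ with $i\neq0$ generate a maximal ideal. Let $\widehat P$ be the completion there; it contains $\widehat\T_z$. Conjugating by $\operatorname{diag}(Z,1,Z^{-1})$ gives a lift $r:\Gamma\to\GL_m(P)$ of $r_0$.

\emph{Second step: $r$ is a $Q$-deformation over $\widehat P$.} For $\T_j$ we must see that its entries in an artinian quotient are limit functions. By the Artin--Rees lemma, they are combinations of matrix coefficients of the $T(\sigma\sigma_i)$ on the reduction of $M_j$ modulo a power of $\m_{\kappa(z)}$. By Lemma \ref{patch} this reduction is a finite-dimensional subspace of a limit of spaces of forms. Its vectors and linear forms are limits of bounded vectors and linear forms, which proves the claim. Also $T_{|G_v}$ is continuous, since any $\OO$-algebra map from $R^{\rm ps}$ to an affinoid algebra is.

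Equations (a) and (b) hold at a Zariski dense set of points of $X$ in the first case, and at all good weights in the second, by Lemma \ref{identities}. So they hold in $P$. As a conjugacy class is open in its closure, $r$ lies in $Y_\ell$ for all $\ell\neq p$.

At $p$, the pair $(r,\delta)$ maps a small affinoid neighbourhood of the closed point of $\widehat P$ to the ambient space of $\tri$. Let $\lambda$ be good and close to $\kappa(z)$. The products $\EE_i\EE_{-i}$ are small at $\lambda$. So above each point of $\T\otimes k(\lambda)$ there is an annulus of values of $Z$ which lies in our neighbourhood. On this annulus (c) holds, so $r$ is crystalline, with a non-critical refinement of parameter $\delta$. The space of such refined crystalline representations is smooth \cite{Ki}, and its points lie in $\tri$. So the annulus maps into $\tri$ schematically.

Let $\xi$ be the pull-back of a function which vanishes on $\tri$. After shrinking $\Omega$, write $\xi=\sum\xi_i$ with $\xi_i\in P_i$. This Laurent series in $Z$ vanishes on each annulus. So each $\xi_i$ vanishes at all good weights, and is zero. Thus $r$ lies in $Y_p$, with parameter $\delta$.

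\emph{Third step.} Proposition \ref{equations} gives a map $\RR_Q\to\widehat P$ compatible with traces, $\delta$ and $w$. By Lemma \ref{traces} it sends $R_Q$ into $\widehat\T_z$.
\end{pf}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{main}}

Take $Q$ as in Proposition \ref{domain}. Let $M_\infty$ be the projective limit of the completions of the $M_j$ at $z$. It is non-zero, finite and free over $\widehat\OO_{\kappa(z)}[[w]]$, a regular ring of dimension $n+1+|Q|$. By Proposition \ref{maps} this action extends to $R_Q$. We have $I\Pf A=0$, and $V(I)$ is too small to contain an associated prime of $M_\infty$. So $M_\infty$ is a maximal Cohen--Macaulay module over the domain $\bar R_Q$. It is therefore faithful and, as in Diamond's argument \cite{Di}, locally free on the complement of $V(I)$, which is regular.

It follows that $\widehat M=M_\infty/(w)$ has full support on $\bar R=\bar R_Q/(w)$, and is locally free outside $V(I)$. So $\dim\bar R=n+1$, and $\bar R$ is Cohen--Macaulay by Proposition \ref{algebra}. Its associated primes are then outside $V(I)$, and hence $\bar R$ acts faithfully on $\widehat M$.

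The surjection $R\to\widehat\OO_{X,z}$ kills $\Pf A$, since the target is reduced and no component lies in $V(I)$. The action of $\bar R$ on $\widehat M$ factors through it. Therefore
$$\bar R\ \simeq\ \widehat\OO_{X,z},$$
and the support of $M$ is all of $X$ near $z$. Assertions (i)--(iii) follow from Proposition \ref{algebra} and Lemma \ref{tangent}. \hfill$\Box$

\subsection{Proof of Theorem \ref{thmBC}}

Hypothesis (H2) holds with $a=0$ and $b=n$ \cite[\S9.3]{BC}. Let $\pi^n$ be the non-tempered representation which defines $z$, and $\mathbf e$ the idempotent of \cite[\S7.5.1]{BC}. By Rep($m$), a representation $\Pi$ of regular weight with $\mathbf e\Pi\neq0$ is minimal, provided that it is a non-monodromic strongly regular principal series at the non-split primes where $\pi^n$ is one.

At such a prime, the characters of the torus which define these series form a Zariski open set. An irreducible representation whose Jacquet module contains one of them is such a series \cite[\S6.6]{BC}. Take a function on characters which vanishes off this set but not at the character of $\pi^n$, and multiply it by a very dominant element of the torus. By Jacquet's lemma it gives a Hecke operator which is nilpotent on all the irreducible representations outside these series, but not on $\pi^n$. By uniform admissibility a fixed power of it kills them. By the density theorem, the two-sided ideal generated by the product of these powers contains an element $f=\mathbf ef\mathbf e$ which is the identity on $\mathbf e\pi^n$. This proves (H3). Near $z$, the eigenvariety of \cite{BC} lies between the support of $M$ and $X$, so it is equal to $X$.

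Assume now $H^1_f(E,\rho(-1))=0$. The Bloch--Kato condition has codimension $n$ in \eqref{eq:loc}, so $n+d\le n$ and $d=0$. It remains to show that $h$ is odd; the rest then follows from Theorem \ref{main}.

Because of $\pi^n$, the module $\varprojlim_jM_j^{\rm cl}(\kappa(z))$ is non-zero and free over $L[[w]]$. Its support in $\Spec\bar R_Q$ thus has dimension $|Q|$. Let $\mathfrak c\subset\RR_Q$ be the graded ideal generated by the equations (c) for $\lambda=\kappa(z)$. At $p$ we have $H^1_g=H^1_f$ for $\g_{-1}$ and $\g_{-2}$. So the tangent vectors of $\RR_Q/\mathfrak c$ of negative degree lie in $H^1_f(E,\rho(-1))$ or in $H^1_f(\Q,L(-1))$, and the latter also vanishes \cite[\S5.2.3]{BC}. Hence $\RR_Q/\mathfrak c$ has no element of negative degree, and $I\subset\mathfrak c$.

At a point of the support outside $V(I)$, Lemmas \ref{traces} and \ref{identities} would show that $\mathfrak c$ vanishes, which is absurd. So the support lies in the spectrum of $\bar R_Q/I=L[[w]]/(\Pf A)$, and $\Pf A=0$ in $L[[w]]$. But $A$ is generic there by Proposition \ref{domain}, so $h$ is odd. \hfill$\Box$

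\subsection{Proof of Theorem \ref{thmell}}

The curve does not have complex multiplication by $E$, since its bad primes split in $E$. So (H1) holds, with weights $(-1,0)$. The two Frobenius eigenvalues are distinct, and we take for $\varphi_1$ one of negative valuation. Comparing complex absolute values shows that $(\varphi_1,1,p^{-1},\varphi_2)$ is regular. This is (H2).

The modular form of $\mathcal A$, refined by $p\varphi_1$, lies in a Coleman family. Take classical members of even weights $k\to\infty$ such that $k/2\to1$ in the weight space. They have the level of $\mathcal A$ and trivial character, and eventually its inertial types and monodromy. Their sign over $E$ is $-1$, because the bad primes split. By AC each of them gives a non-tempered representation of $\mathrm U(4)$, of type $\mathbf e$ for one idempotent $\mathbf e$ as in \cite[\S7.5.1]{BC}. By Rep(4), $\mathbf e$ kills the non-minimal representations.

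The refinement $(\varphi_{1,k},1,p^{-1},\varphi_{2,k})$ is accessible \cite[\S8.2.1]{BC}. It gives a point with weights $(-k/2,-1,0,k/2-1)$ and with $(\delta_i(p))=(\alpha_k,p,p^{-1},\alpha_k^{-1})$, where $\alpha_k$ is the $U_p$-eigenvalue. We fix the second weight. The eigenvariety is finite over the product of the weight space with $\mathbb G_m$, so a subsequence of these points converges. Its limit $z$ satisfies (H3) with $f=\mathbf e$.

The integer $h$ is odd, by \cite{DD} applied to $\mathcal A$ and to its twist by $E$. Theorem \ref{main} with $e=0$ gives the result, in view of the identity
\begin{equation}\label{eq:excess}
hd+\binom{h-d'+1}2=\binom{h+1}2+h(d-d')+\binom{d'}2 .
\end{equation}
\hfill$\Box$

\subsection{Remarks and questions}

In \cite{BC}, the bound \eqref{eq:BC} is proved for the dimension of the subspace $\mathrm{Ext}_T(1,\rho)$ of $H^1_f(E,\rho)$. Under their hypotheses Theorem \ref{thmBC} forces the two spaces to coincide, so it is the equality case of their theorem as they state it.

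We have not proved that $d=0$. By \eqref{eq:excess}, when $e=n$ and $h\ne2$, the inequality \eqref{eq:BC} holds if and only if $d=d'\le1$. So their assumption on $\rho(-1)$ cannot be removed from \eqref{eq:BC} without nearly proving that $d=0$.

When the sign of $\rho$ is $+1$, Theorem \ref{main} describes $X$ at $z$ as soon as $z$ exists, but we do not know whether $h\geq1$ implies (H3). We have also not treated CM fields of higher degree. There the units contribute variables of degree $2$ and equations of degree $0$.

\end{document}
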